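\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\textbf{The fractional porous medium equation:\\ optimal data, uniqueness and non-uniqueness}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study very weak solutions of
$$
\partial_tu+(-\Delta)^{\sigma/2}(|u|^{m-1}u)=0,\qquad x\in\R^N,\ t>0,
$$
for $0<\sigma<2$ and all $m>0$, $m\ne1$. We classify the nonnegative solutions with no additional hypothesis of growth or regularity. Each of them has an initial trace and is determined by it, and a Radon measure $\mu$ is a trace if and only if $w^{1/m}+(-\Delta)^{\sigma/2}w=\mu$ has a nonnegative solution. For $m>1$ we turn this into an explicit growth condition. For data of any sign, including all of $L^1(\R^N)$, we prove existence and uniqueness of a solution that is locally in $L^1_xL^\infty_t$. A restriction of this kind is necessary: every $f\in L^1(\R^N)$ is the initial value of infinitely many very weak solutions in $C([0,\infty);L^1(\R^N))$.
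\end{abstract}

\tableofcontents

\section{Introduction}

We look for the largest classes of data and of solutions in which one can solve uniquely the Cauchy problem
\begin{equation}\label{main}
\left\{
\begin{array}{ll}
\partial_tu+\A u^m=0,&\quad x\in\R^N,\ t>0,\\[2mm]
u(\cdot,0)=f,&\quad x\in\R^N.
\end{array}\right.
\end{equation}
Here $N\ge1$, $0<\sigma<2$, $m>0$, powers are odd ($u^m=|u|^{m-1}u$), and $\A=(-\Delta)^{\sigma/2}$ is the operator with symbol $|\xi|^\sigma$,
$$
\A g(x)=C_{N,\sigma}\,\mathrm{P.V.}\int_{\R^N}\frac{g(x)-g(y)}{|x-y|^{N+\sigma}}\,dy .
$$
The linear case is treated in \cite{BPSV,BSV}, and we assume $m\ne1$ throughout.

The basic theory is due to de Pablo, Quir\'os, Rodr\'{\i}guez and V\'azquez \cite{PQRV}. Their main theorem gives a unique weak energy solution for every $f\in L^1(\R^N)$ when $m>m_*=(N-\sigma)_+/N$. For $m\le m_*$ they obtain a unique strong solution if in addition $f\in L^p(\R^N)$ with $p>(1-m)N/\sigma$. For general integrable data they show that the mild (semigroup) solution is a very weak one.

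These results have since been extended in several directions. Very weak solutions are unique if they are bounded \cite{TEJ,GMP2} or have finite energy \cite{TEJ2}. Finite measures are allowed as data when $m>m_*$ \cite{V,GMP1}. For $m<1$, Bonforte and V\'azquez \cite{BV} constructed solutions with data integrable against $(1+|x|)^{-a}$, $a<N+\sigma/m$. The works closest to ours concern solutions that stay in such a weighted space. Ruiz-Cases \cite{R} studies their traces, existence and uniqueness for $m_*<m<1$, $N>\sigma$, and Boudaoud, de Pablo and Quir\'os \cite{BPQ} address uniqueness of the nonnegative ones for $m\le m_*$, with functions as data.

For the local equation, $\sigma=2$, nonnegative solutions have long been understood without any such restriction \cite{AC,BCP,P1,DK1,DK2,HP,P2}. We obtain the corresponding theory for \eqref{main}, in the whole range of exponents. To our knowledge, neither the optimal class of data nor uniqueness without a growth assumption was known for any $m\neq 1$. We also show that for solutions of changing sign the unrestricted uniqueness statement is false, and we give conditions that restore it.

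The positive results come from a maximum principle for the time primitive of $u^m$ that requires almost no regularity. It is in the spirit of the Aleksandrov--Bakelman--Pucci estimate \cite{Tso}, with an obstacle problem in place of the convex envelope, as in \cite{GS}. The use of the time primitive at infinity goes back to Herrero and Pierre \cite{HP}, and the comparison of potentials after a time shift to Pierre \cite{P1}. The counterexamples use staircase laminates \cite{F}. Our staircase is the one with which Colombo and Tione \cite{CT} constructed non-classical $p$-harmonic functions. We realize it by alternating oscillations in space and in time, through a transference argument like Bourgain's \cite{Bou}.

\section{Main results}

Let $Q_T=\R^N\times(0,T)$, $0<T\le\infty$, and
$$
\rho(x)=(1+|x|)^{-N-\sigma},\qquad L^1_\rho=L^1(\R^N,\rho\,dx).
$$
Of a \emph{very weak solution} we ask only what is needed for the equation to hold in the sense of distributions, see Definition~\ref{def:vw}. A nonnegative Radon measure $\mu$ is called \emph{admissible} if there is $0\le w\in L^1_\rho$, with $w^{1/m}\in L^1_\loc$, such that
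\begin{equation}\label{ell}
w^{1/m}+\A w=\mu\qquad\text{in }\mathcal D'(\R^N).
\end{equation}

\begin{Theorem}\label{T1}
Every nonnegative very weak solution in $Q_T$ has an initial datum $\mu$, and the map $u\mapsto\mu$ is a bijection from the set of these solutions onto the set of admissible measures. In particular, all of them extend to $Q_\infty$.
\end{Theorem}

For $m>1$ admissibility is a growth condition.

\begin{Theorem}\label{T2}
Let $m>1$, $\gamma=\sigma/(m-1)$, and
$$
\ell_\mu(x)=\sup\{r>0:\ \mu(B_r(x))>r^{N+\gamma}\},\qquad\sup\emptyset=0.
$$
Then $\mu$ is admissible if and only if
\begin{equation}\label{growth}
\int_{\R^N}\frac{\ell_\mu(x)^{m\gamma}}{(1+|x|)^{N+\sigma}}\,dx<\infty .
\end{equation}
\end{Theorem}

\noindent\emph{Remarks.} (a) Condition \eqref{growth} depends on how the mass is distributed, and not only on $\mu(B_R(0))$. The density $|x|^{\sigma/m}\log^{-a}(2+|x|)$ is admissible exactly when $am>1$. The measure $\sum_jM_j\delta_{x_j}$, $|x_j|=2^j$, is admissible exactly when $\sum_jM_j^{1+\sigma/(N+\gamma)}2^{-j(N+\sigma)}<\infty$.

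(b) For $\sigma=2$ and $m>1$ there are solutions that blow up in finite time \cite{BCP}. Theorem~\ref{T1} shows that no nonnegative solution does so when $\sigma<2$.

\medskip

We turn to solutions of any sign. We call $u$ \emph{tame} if on each cylinder $B_R\times(\tau,T')$, $0<\tau<T'<T$, it has at least one of the following properties:
\begin{itemize}
\item[(A)] $u$ is bounded from below or from above;
\item[(B)] $u\in L^1_xL^\infty_t$, that is, $\operatorname{ess\,sup}_t|u(\cdot,t)|\in L^1(B_R)$;
\item[(C)] $u\in L^m_tL^\infty_x$;
\item[(D)] $u\in L^{m+1}$.
\end{itemize}

\begin{Theorem}\label{T3}
Let $f\in L^1_\loc(\R^N)$ be such that $|f|$ is admissible; this holds for every $f\in L^1(\R^N)$. There is exactly one tame very weak solution in $Q_T$ with initial datum $f$ such that $u(t)\to f$ in $L^1_\loc$ as $t\to0$. It is global, belongs to $C([0,\infty);L^1_\loc)$, satisfies {\rm(B)}, and depends monotonically on $f$. For $f\in L^1(\R^N)$ it is the mild solution.
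\end{Theorem}

The weak solutions of \cite{PQRV} for $m>m_*$ satisfy (D), and strong solutions satisfy (B). Thus Theorem~\ref{T3} extends the existence and uniqueness theorems of that paper to all exponents, to larger data and to a larger class of solutions.

One would like to remove the word ``tame''. This cannot be done. Put
$$
q_*=\sup_{k>0}\Big(\frac1{1+k}+\frac{mk^m}{1+k^m}\Big);\qquad\text{then }\max\{1,m\}<q_*<m+1 .
$$

\begin{Theorem}\label{T4}
Let $0<\sigma\le2$, $I=[t_0,t_1]$ with $0<t_0<t_1$, and let $E$ be one of the spaces
\begin{itemize}
\item[\rm(i)] $C(I;L^1(\R^N)\cap L^q(\R^N))$, with $\max\{1,m\}\le q<q_*$;
\item[\rm(ii)] $L^1(\R^N;L^r(I))$, with $m<1$ and $1\le r<\infty$;
\item[\rm(iii)] $L^m(I;L^r(\R^N))$, with $m>1$ and $m\le r<\infty$.
\end{itemize}
Let $\bar u$ be a very weak solution in $Q_\infty$ whose restriction to $\R^N\times I$ lies in $E$. Then infinitely many very weak solutions have this same property and coincide with $\bar u$ for $t\notin(t_0,t_1)$.
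\end{Theorem}

\noindent\emph{Remarks.} (a) Apply (i) to the mild solution, with $q=\max\{1,m\}$; for $m>1$ that solution is bounded for $t\ge t_0$. We find that every $f\in L^1(\R^N)$ has infinitely many very weak solutions in $C([0,\infty);L^1(\R^N))$. So the two norms in (B) cannot be interchanged.

(b) Apply (ii) and (iii) to $\bar u=0$. The exponent $\infty$ cannot be replaced by any finite one in (B) when $m<1$, nor in (C) when $m>1$. Endpoint results of this type for the Navier--Stokes equations are in \cite{CL}.

(c) Theorem~\ref{T4} contradicts the comparison estimate stated for sign-changing weighted solutions in \cite[Theorem 3.5]{R}. Its proof, like that of \cite[Proposition 3.1]{BPQ}, builds a test function from smooth approximations $u_\eps$ of the solutions. The resulting errors are treated as small with $\eps$, although the derivatives of that test function are not bounded uniformly in $\eps$. We use neither result. The uniqueness statements of both papers for nonnegative solutions follow from Theorem~\ref{T1}.

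\section{Very weak solutions. Preliminaries}

\subsection{Very weak solutions}

Since $|\A\psi|\le C_\psi\rho$ for $\psi\in C_c^\infty(\R^N)$, $\A V$ is a distribution for every $V\in L^1_\rho$.

\begin{Definition}\label{def:vw}
A \emph{very weak solution} in $Q_T$ is a function $u\in L^1_\loc(Q_T)$ such that $u^m\in L^1_\loc((0,T);L^1_\rho)$ and $\partial_tu+\A u^m=0$ in $\mathcal D'(Q_T)$. It has the Radon measure $\mu$ as \emph{initial datum} if $u^m\in L^1((0,T');L^1_\rho)$ for all $T'<T$ and, for almost every $t$,
\begin{equation}\label{int}
u(t)+\A U(t)=\mu,\qquad U(t):=\int_0^tu^m(s)\,ds .
\end{equation}
\end{Definition}

For any very weak solution there is a set of times of full measure, which we call \emph{regular}, at which $u(t)\in L^1_\loc$ and between which $u(t)+\A\int_s^tu^m=u(s)$. Statements about $u(t)$ refer to such times. If $s$ is regular, $u(s+\cdot)$ has initial datum $u(s)$. If $u\ge0$, \eqref{int} shows that $u(t)$ stays bounded in $L^1_\loc$ as $t\to0$.

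\subsection{Bounded data}

We take the following from \cite[Theorems 2.1--2.4, 7.3 and (9.1)]{PQRV}. For $g\in L^1\cap L^\infty$ there is a very weak solution $Sg\in C([0,\infty);L^1)$ with datum $g$. The map $S$ is odd, order preserving and contractive in $L^1$, and $|Sg|\le\|g\|_\infty$. Its extension by density to $L^1$ is the mild solution. If $m>1$,
\begin{equation}\label{smooth}
\|Sg(t)\|_\infty^{m-1}\le Ct^{-N/(N+\gamma)}\|g\|_1^{\sigma/(N+\gamma)} .
\end{equation}
If $g\ge0$, the B\'enilan--Crandall estimate \cite{BC} holds:
\begin{equation}\label{BC}
t^{1/(m-1)}Sg\ \text{ is nondecreasing in $t$ if $m>1$, and nonincreasing if $m<1$.}
\end{equation}
We write $U_g(t)=\int_0^t(Sg)^m$. Integrating \eqref{BC} we get, for $g\ge0$,
\begin{equation}\label{BC2}
(Sg)^m(t)\le CU_g(2t)/t,\qquad\text{and}\quad(Sg)^m(t)\le CU_g(t)/t\ \text{ if }m<1 .
\end{equation}

\subsection{Linear theory in balls}

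The facts on balls that we need are classical \cite{Lan,Buc,Sil}. Let $G_R$ be the Green operator of $\A$ in $B_R=B_R(0)$ with zero exterior values. Its kernel is nonnegative, symmetric and positive definite, and $\A G_R\nu=\nu$ in $B_R$ for every finite measure $\nu$. It is compact on $L^1(B_R)$, and $G_R\nu$ is bounded near $\partial B_R$ if $\nu$ is a bounded function there. The Poisson kernel is
$$
P_R(x,y)=c\,\Big(\frac{R^2-|x|^2}{|y|^2-R^2}\Big)^{\sigma/2}|x-y|^{-N},\qquad|x|<R<|y| .
$$
Average $G_R\delta_0$ and $P_R(0,\cdot)$ smoothly over $R\in(r,2r)$. This gives nonnegative functions $\Gamma_r$ and $\eta_r=r^{-N}\eta_1(\cdot/r)$ with
\begin{equation}\label{mean}
\A\Gamma_r=\delta_0-\eta_r,\qquad\operatorname{supp}\Gamma_r\subset\overline{B_{2r}},\qquad\int\Gamma_r=Cr^\sigma,
\end{equation}
where $\eta_1+|\nabla\eta_1|\le C\rho$, and $\eta_1\ge c\rho$ outside $B_2$. If $V\in L^1_\rho$ and $\A V$ is a Radon measure in an open set, then at distance more than $2r$ from its complement
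\begin{equation}\label{rep}
V=\eta_r*V+\Gamma_r*\A V .
\end{equation}
Taking $r$ small, we see that a bounded sequence $V_j$ in $L^1_\rho$ is precompact in $L^1_\loc$ if on each ball the $\A V_j$, for $j$ large, are measures of bounded variation uniformly in $j$.

\begin{Lemma}\label{Lell}
Let $V\in L^1_\rho$ satisfy $V\le0$ outside $B_R$ and
\begin{equation}\label{bdry}
\int_{R-\eps<|x|<R}V_+=o(\eps^{\sigma/2})\qquad\text{as }\eps\to0 .
\end{equation}
If $\A V\le h$ in $B_R$, where $h\in L^1(B_R)$ and $h\le0$ a.e.\ on $\{V>0\}$, then $V\le0$.
\end{Lemma}

\begin{proof}
Mollify $V$, apply $\A\Phi(V)\le\Phi'(V)\A V$ with $\Phi$ a smooth convex approximation of the positive part vanishing on $(-\infty,0]$, and pass to the limit. This gives Kato's inequality $\A V_+\le0$ in $B_R$. Average the mean value inequality $V_+\le\int P_r(\cdot,y)V_+(y)\,dy$ over $r\in(R-\eps,R-\eps/2)$. For almost every $x\in B_R$ and small $\eps$ we get $V_+(x)\le C_x\eps^{-\sigma/2}\int_{R-\eps<|y|<R}V_+$, which tends to zero.
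\end{proof}

\section{A maximum principle}

If $u_1,u_2$ have the same datum, then $W=U_1-U_2$ satisfies $\A W=u_2-u_1$ and $\partial_tW=u_1^m-u_2^m$. Hence $\partial_tW\le0$ wherever $\A W>0$. We show that this forces $W\le0$ under a one-sided integrability condition. In this section $T<\infty$. We say that a pair $(W,h)$ satisfies (H) in $B_R$ if, in $B_R\times(0,T)$,
\begin{equation}\tag{H}
h\le b(x)+h_1,\qquad\partial_tW\le\beta(t)+h_2,
\end{equation}
with $b\in L^1(B_R)$, $\beta\in L^1(0,T)$, $h_1\in L^p$ and $h_2\in L^{p'}$ for some $1\le p\le\infty$. As $h$ and $\partial_tW$ will always be integrable, either of the bounds $h\le b(x)$, $\partial_tW\le\beta(t)$ implies (H).

\begin{Lemma}\label{Lloc}
Let $B=B_R$, $W\in W^{1,1}((0,T);L^1_\rho)$ and $h\in L^1(B\times(0,T))$ satisfy {\rm(H)}. Assume that $W(0)\le0$, and that each $W(t)$ is nonpositive outside $B$ and satisfies \eqref{bdry}. If $\A W(t)\le h(t)$ in $B$ for almost every $t$, and $\partial_tW\le0$ a.e.\ on $\{h>0\}$, then $W\le0$.
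\end{Lemma}

\begin{proof}
Write $G=G_R$. The hypotheses also hold for the pair
$$
W-G(b-k)_+-\int_0^t(\beta-k)_+,\qquad h-(b-k)_+,
$$
which tends to $(W,h)$ as $k\to\infty$. So we may take $b,\beta$ bounded. Replacing $h$ by $h_+$, we are left with
$$
0\le h\in L^p,\qquad(\partial_tW)_+\in L^{p'},\qquad h\,(\partial_tW)_+=0 .
$$
In particular $W(t)_+\in L^{p'}(B)$. For $0\le\nu\in L^p(B)$ put
$$
J_t(\nu)=\int_BW(t)\,\nu-\frac12\int_B\nu\,G\nu\in[-\infty,\infty),\qquad F(t)=\sup_\nu J_t(\nu)\ge0 .
$$
Then $F(0)=0$. Small multiples of $\chi_{\{W(t)>0\}}$ show that $F(t)=0$ implies $W(t)\le0$.

\smallskip
\noindent{\sc Step 1.} \emph{For almost every $t$ the supremum is attained at some $\nu_t\le h(t)$.} The set $\{0\le\nu\le h(t)\}$ is convex and weakly compact in $L^1(B)$. On it $J_t$ is concave and, by Fatou's lemma, upper semicontinuous. Let $\nu_t$ be a maximizer on this set. Since $J_t(\nu_t)\ge0$, both integrals in $J_t(\nu_t)$ are finite. Put $V=W(t)-G\nu_t$.

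The variation $\nu_t+\eps\min\{1,h(t)-\nu_t\}\chi_{\{V>0\}}$ shows that $\nu_t=h(t)$ a.e.\ on $\{V>0\}$. As $\A V\le h(t)-\nu_t$ and $V\le W(t)$, Lemma~\ref{Lell} gives $V\le0$. The variation $(1-\eps)\nu_t$ gives $\int W(t)\nu_t\ge\int\nu_tG\nu_t$. Therefore, for every $0\le\nu\in L^p(B)$,
$$
J_t(\nu)\le\int\nu\,G\nu_t-\frac12\int\nu\,G\nu\le\frac12\int\nu_tG\nu_t\le J_t(\nu_t).
$$

\noindent{\sc Step 2.} Use $\nu_t$ as a competitor at an earlier time $s\ge 0$. By Step 1,
$$
F(t)\le F(s)+\int_Bh(t)\int_s^t(\partial_tW)_+ .
$$
Extend $h$ and $\partial_tW$ by zero to negative times, and let $D_\eps(t)$ be the last integral with $s=t-\eps$. Iterating, $F(t)\le\sum_{j\ge0}D_\eps(t-j\eps)$ for almost every $t$. The integral of this sum over $(0,T)$ is at most
$$
(T+\eps)\int_0^T\!\!\int_Bh(t)\;\frac1\eps\int_{t-\eps}^t(\partial_tW)_+ .
$$
The time averages converge to $(\partial_tW)_+$ in $L^{p'}$ if $p'<\infty$, and boundedly almost everywhere if $p'=\infty$. So this expression tends to $T\iint h\,(\partial_tW)_+=0$. Hence $F=0$ almost everywhere.
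\end{proof}

We now pass to the whole space. The only information at infinity is a bound in $L^1_\rho$, and we allow small errors.

\begin{Proposition}\label{Pmax}
Let $0\le Y\in L^1_\rho$ and $0\le c\in L^1(0,T)$. Let $W_n\in W^{1,1}((0,T);L^1_\rho)$, $h_n\in L^1_\loc(\R^N\times[0,T])$ and $0\le e_n\in L^1_\loc(\R^N)$ satisfy:
\begin{itemize}
\item[\rm(i)] $W_n(0)\le0$, and $W_n(t)\le Y$ for all $t$;
\item[\rm(ii)] $\A W_n(t)\le h_n(t)+e_n$ for almost every $t$, and $e_n\to0$ in $L^1_\loc$;
\item[\rm(iii)] $\partial_tW_n\le c(t)\delta^m$ a.e.\ on $\{h_n>-\delta\}$, for every $\delta>0$;
\item[\rm(iv)] each pair $(W_n,h_n)$ satisfies {\rm(H)} in each ball $B_R$.
\end{itemize}
Then $W_n(t)_+\to0$ in $L^1_\loc$ for every $t$. In particular, a single function $W$ satisfying these hypotheses with $e_n=0$ is nonpositive.
\end{Proposition}

\begin{proof}
Let $Y_R=\int P_R(\cdot,y)Y(y)\,dy$ in $B_R$, and $Y_R=Y$ outside. The formula for $P_R$ gives
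$$
\frac1{R_0}\int_{R_0}^{2R_0}R^{-\sigma}Y_R(0)\,dR\le C\int_{|y|>R_0}Y\rho\longrightarrow0\qquad\text{as }R_0\to\infty .
$$
By Lebesgue's differentiation theorem, $\int_{R-\eps<|x|<R}Y=O(\eps)$ for almost every $R$. So there are arbitrarily large radii $R$ with this property for which $R^{-\sigma}Y_R(0)$ is arbitrarily small. Fix one of them. Then $Y_R\in L^1_\rho$, $\A Y_R=0$ in $B_R$, and $|D^jY_R|\le C_jR^{-j}Y_R(0)$ in $B_{R/2}$.

Take $\zeta\in C_c^\infty(B_{1/2})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{1/4}$, and put $\Psi=(1-\zeta(x/R))Y_R$. This function is nonnegative, vanishes in $B_{R/4}$, and equals $Y$ outside $B_R$. In $B_R$,
$$
-\A\Psi=\A\big(\zeta(\cdot/R)Y_R\big)\le\delta:=CR^{-\sigma}Y_R(0)+R^{-1}.
$$
Lemma~\ref{Lloc} applies to $W_n-\Psi-G_Re_n-\delta^m\int_0^tc$, with $h=h_n+\delta$. Hence $W_n(t)\le G_Re_n+\delta^m\|c\|_1$ in $B_{R/4}$. Let $n\to\infty$, and then $R\to\infty$ along radii for which $\delta\to0$.
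\end{proof}

\section{Admissible data}

We say that $v$ is a \emph{$K$-supersolution} for a Radon measure $\mu\ge0$ if
$$
0\le v\in L^1_\rho,\qquad v^{1/m}\in L^1_\loc,\qquad\mu\le Kv^{1/m}+\A v .
$$

\subsection{The elliptic problem}

The first lemma is the method of sub- and supersolutions, in the form of \cite{MP}.

\begin{Lemma}\label{Lsub}
If $v$ is a $K$-supersolution and $n\ge K$, the equation $nw^{1/m}+\A w=\mu$ has a solution with $0\le w\le v$.
\end{Lemma}

\begin{proof}
Let $\mu_j=\mu\chi_{B_j}$ and $G=G_{2j}$. The map $w\mapsto\min\{v,\tilde w_+\}$, where $\tilde w=G(\mu_j-nw^{1/m})$, is continuous and compact on $\{0\le w\le v\}\subset L^1(B_{2j})$. By Schauder's theorem it has a fixed point $w$. Since $w\le G\mu_j$, both $w$ and $\tilde w$ are bounded near $\partial B_{2j}$. In $B_{2j}$ we have
$$
\A(\tilde w-v)\le Kv^{1/m}-nw^{1/m},\qquad\A(-\tilde w)\le nw^{1/m}.
$$
Moreover, $w=v$ where $\tilde w>v$, and $w=0$ where $\tilde w<0$. Lemma~\ref{Lell} gives $0\le\tilde w\le v$, so $w=\tilde w$. Let $j\to\infty$, using the compactness noted after \eqref{rep} and dominated convergence.
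\end{proof}

For $m>1$ we need a smooth version of $\ell_\mu$. Note that $m\gamma=\gamma+\sigma$. Given $1\le w\in L^1_\rho$, let $\lambda(x)$ be the unique positive root of
\begin{equation}\label{lambda}
\lambda^\gamma=\int_{\R^N}\frac{w(y)\,dy}{(\lambda^2+|x-y|^2)^{(N+\sigma)/2}} .
\end{equation}
Put $D(x,y)=\lambda(x)+\lambda(y)+|x-y|$ and $\kappa=D^{-N-\sigma}$.

\begin{Lemma}\label{Lscale}
With constants depending only on $N,m,\sigma$, we have $|\nabla\lambda|\le C$,
\begin{equation}\label{self}
\int\lambda(y)^{m\gamma}\kappa(x,y)\,dy\le C\lambda(x)^\gamma,
\end{equation}
and $|\A\lambda^{m\gamma}|\le C\lambda^\gamma$. In particular $\lambda^{m\gamma}\in L^1_\rho$.
\end{Lemma}

\begin{proof}
Take logarithms in \eqref{lambda}. The difference of the two sides has $\lambda$-derivative at least $\gamma/\lambda$, and its derivatives of order $j\ge1$ in $(\lambda,x)$ are $O(\lambda^{-j})$. Implicit differentiation gives $|\nabla\lambda|\le C$ and $|D^2\lambda|\le C/\lambda$. Hence $D(x,y)$ is comparable to $\lambda(x)+|x-y|$, and $\lambda(x)^\gamma$ is comparable to $\int w(z)\kappa(x,z)\,dz$.

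The function $D$ satisfies the triangle inequality. Therefore $D(x,z)\le2D(y,z)D(x,y)/\lambda(y)$, and integration against $w(z)$ gives
$$
\lambda(y)\le C\lambda(x)^{1-\theta}D(x,y)^\theta,\qquad\theta=\frac{N+\sigma}{N+\sigma+\gamma}<1 .
$$
It follows that $\int\lambda(y)^\sigma\kappa(x,y)\,dy\le C$. The triangle inequality also gives $\kappa(x,y)\kappa(y,z)\le C\kappa(x,z)(\kappa(x,y)+\kappa(y,z))$. Thus
$$
\int\lambda(y)^{\gamma+\sigma}\kappa(x,y)\,dy\le C\iint w(z)\lambda(y)^\sigma\kappa(x,y)\kappa(y,z)\,dy\,dz\le C\int w(z)\kappa(x,z)\,dz,
$$
which is \eqref{self}. To estimate $\A\lambda^{m\gamma}(x)$, use the derivative bounds for $|y-x|<c\lambda(x)$, with $c$ small, and \eqref{self} elsewhere.
\end{proof}

The next result contains Theorem~\ref{T2}.

\begin{Proposition}\label{Padm}
The following are equivalent: {\rm(a)} $\mu$ is admissible; {\rm(b)} $\mu$ has a $K$-supersolution for some $K$; {\rm(c)} it has one for every $K>0$. If $m>1$, they are also equivalent to \eqref{growth}.
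\end{Proposition}

\begin{proof}
Clearly (a) implies (b), and (c) implies (a) by Lemma~\ref{Lsub}. If $v$ is a $K$-supersolution and $a\ge1$, then $av$ is a $Ka^{1-1/m}$-supersolution. So (b) implies (c) when $m<1$. Assume from now on that $m>1$.

\smallskip
\noindent{\sc Step 1.} \emph{If {\rm(b)} holds, then $a\mu$ satisfies \eqref{growth} for every $a>0$.} Define $\lambda$ with $w=1+v$. Let $r\ge M\lambda(x)$, $M\ge1$, and $I=\int v(y)(r^2+|x-y|^2)^{-(N+\sigma)/2}dy$. Then $I\le\lambda(x)^\gamma\le M^{-\gamma}r^\gamma$. Test the supersolution inequality with a standard cut-off function of $B_r(x)$. By H\"older's inequality,
$$
\mu(B_r(x))\le Cr^N\big(K(r^\sigma I)^{1/m}+I\big)\le C(KM^{-\gamma/m}+M^{-\gamma})\,r^{N+\gamma}.
$$
Thus $\ell_{a\mu}\le M\lambda$ for $M$ large, and Lemma~\ref{Lscale} applies.

\smallskip
\noindent{\sc Step 2.} \emph{If \eqref{growth} holds, there is a $K_0$-supersolution, with $K_0=K_0(N,m,\sigma)$.} Define $\lambda$ with $w=1+\ell_\mu^{m\gamma}$, and let $r=\lambda(x)$. Suppose that $\mu(B_r(x))>(Mr)^{N+\gamma}$ with $M\ge2$. Then $\ell_\mu\ge Mr$ in $B_r(x)$, and \eqref{lambda} gives $r^\gamma\ge c(Mr)^{m\gamma}r^{-\sigma}$, which bounds $M$. Therefore
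\begin{equation}\label{massb}
\mu(B_{\lambda(x)}(x))\le C\lambda(x)^{N+\gamma}.
\end{equation}
Let $r(y)=c\lambda(y)$, with $c$ so small that $\lambda$ is comparable to $\lambda(y)$ in $B_{2r(y)}(y)$, and that $y'\in B_{r(y)}(y)$ implies $y\in B_{\lambda(y')}(y')$. The function $\lambda(y)^\sigma\kappa(x,y)$ is comparable to its average in $y$ over $B_{r(y)}(y)$. By Fubini's theorem, \eqref{massb} and \eqref{self},
\begin{equation}\label{selfmu}
\int\lambda(y)^\sigma\kappa(x,y)\,d\mu(y)\le C\int\lambda(y')^{\sigma+\gamma}\kappa(x,y')\,dy'\le C\lambda(x)^\gamma .
\end{equation}
Now spread the mass at $y$ to the scale $r(y)$:
$$
H(x)=\int\Gamma_{r(y)}(x-y)\,d\mu(y),\qquad g(x)=\int\eta_{r(y)}(x-y)\,d\mu(y).
$$
By \eqref{mean} and \eqref{selfmu}, $\int H(x)\kappa(0,x)\,dx<\infty$, $g\le C\lambda^\gamma$, and $\mu=\A H+g$. So $v=H+\lambda^{m\gamma}$ belongs to $L^1_\rho$, and $\mu\le\A v+K_0\lambda^\gamma\le\A v+K_0v^{1/m}$.

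\smallskip
\noindent{\sc Step 3.} If (b) holds, the previous steps give a $K_0$-supersolution $v$ for $a\mu$. Then $v/a$ is a $K_0a^{1/m-1}$-supersolution for $\mu$. Since $a$ is arbitrary, (c) follows.
\end{proof}

\subsection{An estimate for the evolution}

\begin{Lemma}\label{Lest}
Let $v$ be a $K$-supersolution for $\mu$, let $0\le w\le v$, and let $g\in L^1\cap L^\infty$ satisfy $0\le g\le\mu-\A w$. Then $U_g(t)\le2v$ for $t\le(4K)^{-m}$.
\end{Lemma}

\begin{proof}
Put $a(t)=1+(4K)^mt\in[1,2]$ and $W=U_g+w-av$. Then $W(0)\le0$, $W$ is bounded above, and
$$
\A W\le\mu-Sg-a(\mu-Kv^{1/m})\le h:=2Kv^{1/m}-Sg .
$$
On $\{h>-\delta\}$ we have $\partial_tW=(Sg)^m-(4K)^mv\le2^m\delta^m$. Since $h\le2Kv^{1/m}$, (H) holds. Proposition~\ref{Pmax} gives $W\le0$.
\end{proof}

Let $|f|$ be admissible and $T<\infty$. Choose a $K$-supersolution $v$ for $|f|$ with $K\le1$ and $(4K)^{-m}\ge2T$. Then $-\A v\le v^{1/m}$. By Lemma~\ref{Lest}, \eqref{BC2} and $|Sg|\le S|g|$, every $g\in L^1\cap L^\infty$ with $|g|\le|f|$ satisfies
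\begin{equation}\label{apriori}
\int_0^T|Sg|^m\,dt\le2v,\qquad|Sg(t)|^m\le Cv/t\quad\text{for }t\le T .
\end{equation}

\section{Uniqueness and initial traces}

Given $f\in L^1_\loc$, we write $g_n=\max\{-n,\min\{f,n\}\}\chi_{B_n}$.

\subsection{Data that are functions}

Part (i) of the next result proves the uniqueness in Theorem~\ref{T3}, since $U$ determines $u$.

\begin{Proposition}\label{Pcomp}
Let $|f|$ be admissible and let $u$ be a very weak solution in $Q_T$.
\begin{itemize}
\item[\rm(i)] Let $u$ have datum $f$. Assume either that $u\ge0$, or that $u$ is tame and $u(t)\to f$ in $L^1_\loc$. Then $U_{g_n}(t)\to U(t)$ in $L^1_\loc$ for every $t<T$.
\item[\rm(ii)] Let $u\ge0$ have datum $f+\A H$, where $0\le H\in L^1_\rho$. Then $(U(t)-U_{g_n}(t)-H)_+\to0$ in $L^1_\loc$ for every $t<T$.
\end{itemize}
\end{Proposition}

\begin{proof}
We work on $(0,T')$, $T'<T$, with $v$ as in \eqref{apriori} for that interval. Put $H=0$ in (i). If $u\ge0$, let $\tau_n=0$ and $e_n=|f-g_n|$. Otherwise let $\tau_n\downarrow0$ be regular times and $e_n=|u(\tau_n)-g_n|$. Define
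\begin{align*}
W_n(t)&=\int_{\tau_n}^{\tau_n+t}u^m-U_{g_n}(t)-H-\eps a(t)v,\\
h_n(t)&=Sg_n(t)-u(\tau_n+t)+\eps a(t)v^{1/m},
\end{align*}
where $\eps\ge0$ and the increasing function $a\ge1$ are chosen below, with $\eps a\le1$. Hypotheses (i) and (ii) of Proposition~\ref{Pmax} hold by \eqref{int} and \eqref{apriori}.

To check (H), recall that $Sg_n$ is bounded, and put $v^{1/m}$ into $b$. If $u$ is bounded below or satisfies (B), then $h_n\le b(x)$. If $u$ is bounded above or satisfies (C), then $\partial_tW_n\le\beta(t)$. In case (D) we take $p=m+1$.

It remains to check (iii). On $\{h_n>-\delta\}$ we have $u<Sg_n+d$, where $d=\delta+\eps av^{1/m}$ and $u$ is evaluated at time $\tau_n+t$. If $m<1$, take $\eps=0$; then $\partial_tW_n\le2\delta^m$ there. If $m>1$, we use \eqref{apriori} and the inequalities
$$
\delta v^{1-1/m}\le\eps v+\eps^{1-m}\delta^m,\qquad d^m\le C(\delta^m+\eps av).
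$$
They give
$$
u^m-(Sg_n)^m\le Cd\big(|Sg_n|^{m-1}+d^{m-1}\big)\le C_1t^{1/m-1}\big(\eps av+\eps^{1-m}\delta^m\big),
$$
with $C_1$ independent of $n,\eps,a,\delta$. Choose $a(t)=\exp(mC_1t^{1/m})$ and $\eps>0$ small. Then $\partial_tW_n\le C_1\eps^{1-m}t^{1/m-1}\delta^m$ on $\{h_n>-\delta\}$, as required.

Proposition~\ref{Pmax} gives $W_n(t)_+\to0$. Letting $\eps\to0$ we obtain (ii) and one half of (i). The other half is the same argument applied to $-u$ and $-f$.
\end{proof}

\subsection{Nonnegative solutions}

\begin{Proposition}\label{Pnec}
If a very weak solution $u\ge0$ has initial datum $\mu$, then $\mu$ is admissible. If $\mu=f\in L^1_\loc$, then $U_{g_n}\uparrow U$, and $Sg_n(t)\uparrow u(t)$ at every regular time.
\end{Proposition}

\begin{proof}
Once $f$ is known to be admissible, the second assertion follows from Proposition~\ref{Pcomp}(i), monotone convergence and \eqref{int}. By Proposition~\ref{Padm}, it suffices to find a supersolution. Fix a regular time $t_0$.

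\smallskip
\noindent{\sc Case $m>1$.} Let $\theta(t)=(1-t/t_0)^{m/(m-1)}$, so that $-\theta'=C\theta^{1/m}$, and let $v=\int_0^{t_0}\theta u^m$. Multiplying \eqref{int} by $-\theta'$, integrating, and using H\"older's inequality,
$$
\mu=C\int_0^{t_0}(\theta u^m)^{1/m}dt+\A v\le Kv^{1/m}+\A v .
$$

\noindent{\sc Case $m<1$.} By Jensen's inequality $U(t_0)^{1/m}\le C\int_0^{t_0}u\in L^1_\loc$. Assume first that $\mu=f$ is a function. For fixed $n$, the function $W=U_{g_n}-U$ satisfies $\A W\le h:=u-Sg_n$, and $\partial_tW\le\delta^m$ on $\{h>-\delta\}$. Both $W$ and $\partial_tW$ are bounded above, so Proposition~\ref{Pmax} gives $U_{g_n}\le U$. By \eqref{BC2},
$$
g_n=Sg_n(t_0)+\A U_{g_n}(t_0)\le KU_{g_n}(t_0)^{1/m}+\A U_{g_n}(t_0).
$$
Hence $\lim_nU_{g_n}(t_0)$ is a supersolution for $f$.

For general $\mu$, apply what has been proved to $u(s+\cdot)$, with $s<t_0/2$ regular. Then \eqref{BC2} yields $u^m(t_0)\le CU(t_0)$, and by \eqref{int} $U(t_0)$ is a supersolution for $\mu$.
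\end{proof}

\begin{Theorem}\label{Tuniq}
Two nonnegative very weak solutions with the same initial datum coincide.
\end{Theorem}

\begin{proof}
Let $s$ be a regular time of $u_1$, and put $f=u_1(s)$ and $H=U_1(s)$. The common datum is $f+\A H$. By Proposition~\ref{Pnec} applied to $u_1(s+\cdot)$, $f$ is admissible and $U_{g_n}(t)+H\uparrow U_1(s+t)$. Proposition~\ref{Pcomp}(ii) then gives $U_2(t)\le U_1(s+t)$. Let $s\to0$ and exchange the two solutions.
\end{proof}

\begin{Theorem}\label{Ttrace}
Every nonnegative very weak solution has an initial datum.
\end{Theorem}

\begin{proof}
Fix a regular time $t_0$ with $u^m(t_0)\in L^1_\rho$, and let $V_s=\int_s^{t_0}u^m$.

\smallskip
\noindent{\sc Step 1.} \emph{$u(s)$ is bounded in $L^1_\loc$ for $s<t_0$.} If $m<1$, take $\psi=\zeta^k$, where $0\le\zeta\le1$ is a cut-off function and $k\ge1/(1-m)$ is an integer. Then $\A\psi\le k\zeta^{k-1}\A\zeta\le C\psi^m$. So $M(t)=\int u(t)\psi$ satisfies $M'\ge-CM^m$, which bounds $M(s)$ in terms of $M(t_0)$.

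If $m>1$, let $g$ be any bounded function with $0\le g\le u(s)\chi_{B_r}$, and let $M=\int g$. By Proposition~\ref{Pnec}, $u(t_0)\ge Sg(t_0-s)$. Test the equation for $Sg$ with a cut-off function of $B_R$, $R\ge r$, and use \eqref{smooth}:
$$
M-CR^{-\sigma}M^{1+\sigma/(N+\gamma)}\le\int_{B_{2R}}u(t_0)\le CR^{N+\sigma/m}.
$$
The last inequality is H\"older's, for $R\ge1$. If $M$ is large we can take $R=C'M^{1/(N+\gamma)}$ so that the left-hand side is at least $M/2$. Since $\gamma>\sigma/m$, this bounds $M$ independently of $s$ and $g$.

\smallskip
\noindent{\sc Step 2.} \emph{$V_0$ is finite almost everywhere.} For $m<1$ this follows from $u^m\le1+u$. For $m>1$, Proposition~\ref{Pnec} and \eqref{BC} show that $(t-s)^{1/(m-1)}u(t)$ is nondecreasing for every regular $s$, hence also for $s=0$. Choose regular times $t_j\in(2^{-j}t_0,2^{1-j}t_0)$, $j\geq1$. Then
$$
\int_0^{t_0/2}u^m\,dt\le C\sum_j2^{-j}u(t_j)^m\le C\Big(\sum_j2^{-j/m}u(t_j)\Big)^m,
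$$
and the last sum is locally integrable by Step 1.

\smallskip
\noindent{\sc Step 3.} Since $\A V_s\ge-u(t_0)$, formula \eqref{rep} gives $\eta_1*V_s\le V_s+\Gamma_1*u(t_0)$. Thus $\eta_1*V_0$ is finite almost everywhere. Using this at two points more than $4$ apart, we get $V_0\in L^1_\rho$. Then $u(s)=u(t_0)+\A V_s$ converges in $\mathcal D'$ as $s\to0$. The limit $\mu$ is nonnegative, hence a Radon measure, and \eqref{int} holds.
\end{proof}

\section{Existence}

\subsection{Data of any sign}

\begin{proof}[End of the proof of Theorem~\ref{T3}]
Let $f_n^\pm=\min\{f_\pm,n\}\chi_{B_n}$. The solutions $u_{n,k}=S(f_n^+-f_k^-)$ increase with $n$ and decrease with $k$. Put $u=\lim_k\lim_nu_{n,k}$. All the $|u_{n,k}|$ are dominated by $\lim_nS(f_n^++f_n^-)$, which satisfies the bounds \eqref{apriori}. So $u$ satisfies (B), and the $m$-th powers converge in $L^1((0,T);L^1_\rho)$ for each $T<\infty$. For ordered solutions $u_1\ge u_2$ with data $f_1,f_2$, and $0\le\psi\in C_c^\infty$, \eqref{int} gives
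$$
\int(u_1-u_2)(t)\,\psi\le\int(f_1-f_2)\psi+C_\psi\int_0^T\!\!\int(u_1^m-u_2^m)\rho .
$$
Hence both limits hold in $C([0,T];L^1_\loc)$, and $u$ is the required solution. It depends monotonically on $f$ by construction.

If $f\in L^1(\R^N)$, the mild solution with datum $|f|$ is a nonnegative very weak solution \cite[Theorems 2.1 and 8.4]{PQRV}. So $|f|$ is admissible, by Theorem~\ref{Ttrace} and Proposition~\ref{Pnec}. By $L^1$-contraction, $u$ is the mild solution with datum $f$.
\end{proof}

\subsection{Measures}

\begin{proof}[End of the proof of Theorem~\ref{T1}]
In view of Proposition~\ref{Pnec} and Theorems~\ref{Tuniq} and~\ref{Ttrace}, it remains to solve the problem in $Q_T$, for any $T<\infty$ and any admissible $\mu$. Take a $K$-supersolution $v$ with $K\le1$ and $(4K)^{-m}\ge2T$. Applying Lemma~\ref{Lsub} repeatedly, we find $v\ge w_1\ge w_2\ge\dots\ge0$ with
$$
f_n:=nw_n^{1/m}=\mu-\A w_n .
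$$
The $f_n$ are bounded in $L^1_\loc$. Therefore $w_n\downarrow0$ in $L^1_\rho$, and $f_n\to\mu$ in $\mathcal D'$. Choose $\tilde g_n\in L^1\cap L^\infty$ with $0\le\tilde g_n\le f_n$ and $f_n-\tilde g_n\to0$ in $L^1_\loc$. Put $u_n=S\tilde g_n$ and $U_n=U_{\tilde g_n}$. Lemma~\ref{Lest}, used with the supersolutions $v$ and $w_k$, and \eqref{BC2} give
\begin{equation}\label{unif}
U_n(T)\le2v,\qquad u_n^m\le Cv/t,\qquad U_n((4k)^{-m})\le2w_k\quad\text{for }n\ge k .
\end{equation}
For each $t\in(0,T)$, $\A U_n(t)=\tilde g_n-u_n(t)$ is bounded in $L^1_\loc$. So along a subsequence $U_n(t)$ converges almost everywhere for all rational $t$. For almost every $x$ the functions $t^{m/(m-1)}u_n^m(x,t)$ are monotone in $t$ and locally bounded. Any pointwise limit given by Helly's theorem is determined, at its points of continuity, by the limits of $U_n$. Hence $u_n$ converges almost everywhere to some $u$.

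By the second bound in \eqref{unif}, $u_n\to u$ in $L^1_\loc(Q_T)$. By the second and third, $u_n^m\to u^m$ in $L^1((0,T);L^1_\rho)$. We can thus pass to the limit in \eqref{int}.
\end{proof}

\section{Non-uniqueness}

We prove Theorem~\ref{T4}. We treat $u$ and $z=u^m$ as independent unknowns. Adding $(-\A W,\partial_tW)$ to $(u,z)$ preserves the linear equation $\partial_tu+\A z=0$. Fast oscillations of $W$ in space change essentially only $u$, and fast oscillations in time change essentially only $z$. We alternate them to drive the pair to the curve $z=u^m$.

\subsection{Setting}

For $P=(u,z)\in\R^2$ write $y=z^{1/m}$ and
$$
|P|=|u|+|y|,\qquad\Lambda(P)=|u-y|^s|P|^{1-s},
$$
where $s=1/(2q)$ in case (i) and $s=1/(2r)$ in the other two cases. We have $|P+P'|\le c_m(|P|+|P'|)$ for some $c_m\geq1$. By homogeneity and uniform continuity on compact sets, for $F=\Lambda$ or $F=|\cdot|$ and every $\eta>0$,
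\begin{equation}\label{cont}
|F(P)-F(P')|\le\eta|P|+C_\eta|P-P'| .
\end{equation}
In the same way, each of $|y-y'|$ and $|z-z'|^{1/m}$ is at most $\eta|y|$ plus $C_\eta$ times the other.

Let $\|\cdot\|$ be the norm of $E$, and let $\|P\|$ be the norm of $|P|$. A \emph{state} is a pair $P$ of functions on $\R^N\times I$ with $u,y\in E$. In case (i) we also require $u=y$ at $t_0$ and $t_1$.

For $k>0$ and $R>1$ put
$$
\alpha=\frac{1+k}{R+k},\qquad\beta=\frac{R^m+k^m}{R^m(1+k^m)},
$$
and let $\vartheta$ be $R(\alpha\beta)^{1/q}$, $R\alpha\beta^{1/r}$ or $R\alpha^{1/r}\beta^{1/m}$ in cases (i), (ii) and (iii), respectively. At $R=1$ we have $\vartheta=1$, and $d\vartheta/dR$ equals
$$
1-\frac1q\Big(\frac1{1+k}+\frac{mk^m}{1+k^m}\Big),\qquad\frac k{1+k}-\frac{mk^m}{r(1+k^m)},\qquad\frac1{1+k^m}-\frac1{r(1+k)} .
$$
The first number is negative for some $k$ because $q<q_*$. The second is negative for small $k$ because $m<1$, and the third for large $k$ because $m>1$. (Taking $r=1$ and $r=m$, this also shows that $q_*>\max\{1,m\}$.) We fix $k$ and $R$ so that $\vartheta<1$.

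\subsection{The basic step}

\begin{Proposition}\label{Pstep}
There is a constant $C$ with the following property. For every state $P$ and $\eps>0$ there is $W\in C_c^\infty(\R^N\times(t_0,t_1))$ such that $|W|\le\eps$ and $\Pi=(-\A W,\partial_tW)$ satisfies
$$
\|\Pi\|\le C\|\Lambda(P)\|+\eps,\qquad\|\Lambda(P+\Pi)\|\le\eps .
$$
\end{Proposition}

\begin{proof}
By density and \eqref{cont}, we may assume that $u$ and $y$ are continuous with compact support in $\R^N\times I$, and that $u-y$ vanishes for $t$ near $t_0$ and $t_1$.

\smallskip
\noindent{\sc Step 1. The staircase.} Fix $n$, and let $\theta=(\theta_1,\dots,\theta_{2n+2})$ range over the torus $[0,1)^{2n+2}$. At a point $(x,t)$ where $u>y$, put $A=2(1+1/k)|P|$. In the plane with coordinates $(u,y)$ consider the points
$$
Z_0=(u,y),\quad Z_1=(A,y),\quad Z_{2j+2}=R^j(A,-kA),\quad Z_{2j+3}=R^j(RA,-kA),\quad j\ge0 .
$$
We define a walk with $2n+2$ steps, starting at $Z_0$. If it is at $Z_{i-1}$, step $i$ takes it to $Z_i$ when $\theta_i<p_i$. Otherwise it moves along the same line, in the opposite direction, to the diagonal $u=y$, and stays there from then on. We choose
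$$
p_1=\frac{u-y}{A-y},\qquad p_2=\frac{A^m-y^m}{A^m+(kA)^m},\qquad p_{2j+1}=\alpha,\quad p_{2j+2}=\beta\quad(j\ge1).
$$
These numbers lie in $[0,1]$. They are chosen so that the increment $D_i$ of $(u,z)$ at step $i$ has mean zero in $\theta_i$. This increment depends only on $(x,t,\theta_1,\dots,\theta_i)$. It changes only $u$ if $i$ is odd, and only $z$ if $i$ is even. Where $u<y$ we take the opposite of the walk for $-P$, and where $u=y$ we put $D_i=0$. Let $M=\sum_iD_i$.

Let $\Sigma_j$ be the set of $\theta$ with $\theta_{2i+1}<\alpha$ and $\theta_{2i+2}<\beta$ for $1\le i\le j$. If $\theta_1\ge p_1$, then $|M|=|u-y|\le\Lambda(P)$ and $\Lambda(P+M)=0$. If $\theta_1<p_1$, then $A\le A(p_1/\theta_1)^s\le C\Lambda(P)\theta_1^{-s}$, because $p_1\le2|u-y|/A$. Therefore, with $C$ independent of $n$,
\begin{equation}\label{walk}
|M|\le C\Lambda(P)\theta_1^{-s}\sum_{j=0}^nR^j\chi_{\Sigma_j},\qquad\Lambda(P+M)\le C\Lambda(P)\theta_1^{-s}R^n\chi_{\Sigma_n}.
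\end{equation}
Let $\theta'$ collect the odd variables and $\theta''$ the even ones. For functions of $(x,t,\theta)$ let $\|\cdot\|_*$ be, in the three cases, the norm of
$$
L^\infty_t(L^1\cap L^q)_{x,\theta},\qquad L^1_{x,\theta'}L^r_{t,\theta''},\qquad L^m_{t,\theta''}L^r_{x,\theta'} .
$$
Each term in \eqref{walk} is a product of functions of separate variables. By the choice of $s$ and $\vartheta$,
\begin{equation}\label{star}
\|M\|_*\le C\|\Lambda(P)\|,\qquad\|\Lambda(P+M)\|_*\le C\vartheta^n\|\Lambda(P)\| .
\end{equation}
We fix $n$ so that the last quantity is less than $\eps/2$.

\smallskip
\noindent{\sc Step 2. Smoothing.} Each $D_i$ is bounded and has compact support in $\R^N\times(t_0,t_1)$. It is continuous in $(x,t)$ with values in $L^p_\theta$ for every $p<\infty$; where $u=y$ this is because $p_1\to0$. Take Fej\'er means in $\theta$ and mollify in $(x,t)$. We can then replace the nonzero component of $D_i$ by a real finite sum of terms
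\begin{equation}\label{term}
c(x,t)e^{2\pi\mathrm i\,\nu\cdot\theta},\qquad c\in C_c^\infty(\R^N\times(t_0,t_1)),\quad\nu_i\ne0,\quad\nu_j=0\ \text{ for }j>i .
\end{equation}
By \eqref{cont}, this can be done with an arbitrarily small change in the left-hand sides of \eqref{star}. We keep the name $M$ for the new sum.

\smallskip
\noindent{\sc Step 3. Oscillations.} Fix $K>3/\sigma$ and put $\xi_i=\omega^{K^i}$, where $\omega\to\infty$. Define the phases
$$
\Theta_i=\xi_ix_1\quad(i\text{ odd}),\qquad\Theta_i=\xi_i^3t+\iota\,\xi_ix_1\quad(i\text{ even}),
$$
with $\iota=1$ in case (i) and $\iota=0$ otherwise. If $\Phi(x,t,\theta)\ge0$ is continuous, periodic in $\theta$ and compactly supported in $x$, then
\begin{equation}\label{equi}
\|\Phi(x,t,\Theta(x,t))\|\longrightarrow\|\Phi\|_* .
\end{equation}
To see this, approximate the relevant power of $\Phi$ uniformly by trigonometric polynomials and use the Riemann--Lebesgue lemma. In case (i) every nonconstant mode has spatial frequency tending to infinity, so the $x$-integrals converge uniformly in $t$. In case (ii) the inner $t$-integral averages out $\theta''$, uniformly in $x$. What remains is a continuous function of $(x,\Theta'(x))$, and the $x$-integral averages out $\theta'$. In case (iii) the roles are exchanged.

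For $\theta=\Theta$ the term \eqref{term} becomes $\phi=c\,e^{\mathrm i(\xi x_1+\tau t)}$, and
\begin{equation}\label{comm}
\big|\A\phi-|\xi|^\sigma\phi\big|\le C_c(1+|\xi|)^{\sigma/2}\rho .
\end{equation}
For $\sigma=2$ this is Leibniz' rule. For $\sigma<2$ the left-hand side is at most
$$
|\A c|+C\int\frac{|c(x,t)-c(x+h,t)|\,|1-e^{\mathrm i\xi h_1}|}{|h|^{N+\sigma}}\,dh,
$$
and we use $|1-e^{\mathrm i\xi h_1}|\le2\min\{1,|\xi h_1|^{\sigma/2}\}$.

If $i$ is odd, then $|\xi|$ is of order $\xi_i$ and $|\tau|=o(|\xi|^\sigma)$, and we take $W_\phi=-|\xi|^{-\sigma}\phi$. If $i$ is even, then $|\tau|$ is of order $\xi_i^3$ and $|\xi|^\sigma=o(|\tau|)$, and we take $W_\phi=\phi/(\mathrm i\tau)$. By \eqref{comm}, the pair $(-\A W_\phi,\partial_tW_\phi)$ equals $(\phi,0)$ in the first case and $(0,\phi)$ in the second, up to errors. The error in the first component is $o(1)\rho$. The error in the second tends to zero uniformly and has fixed compact support.

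Let $W$ be the real part of the sum of all the $W_\phi$. Then $W\to0$ uniformly and $\|\Pi-M(x,t,\Theta)\|\to0$. Apply \eqref{equi} to $|M|$ and to $\Lambda(P+M)$. By \eqref{cont} and \eqref{star}, $W$ has the required properties for $\omega$ large.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $W_0\in C_c^\infty(\R^N\times(t_0,t_1))$ and $\eps>0$ be arbitrary, and put $P_0=(\bar u-\A W_0,\bar u^m+\partial_tW_0)$. Apply Proposition~\ref{Pstep} repeatedly, with $\eps_n=\eps(2c_m)^{-n}$ at step $n$. We get functions $W_n$ and states $P_n=P_{n-1}+\Pi_n$ with
$$
|W_n|\le\eps_n,\qquad\|\Lambda(P_n)\|\le\eps_n,\qquad\|\Pi_{n+1}\|\le C\eps_n\qquad(n\ge1).
$$
Since $|\sum_{j\ge1}\Pi_{n+j}|\le\sum_{j\ge1}c_m^j|\Pi_{n+j}|$, there is a state $P=(u,z)$ with $\|P-P_n\|\to0$. By \eqref{cont}, $\Lambda(P)=0$, that is, $z=u^m$.

Extend $P_n=(u_n,z_n)$ and $P$ by $(\bar u,\bar u^m)$ outside $I$. Each $P_n$ satisfies $\partial_tu_n+\A z_n=0$ in $Q_\infty$. In all three cases $u_n\to u$ in $L^1_\loc$ and $z_n\to z$ in $L^1(I;L^1_\rho)$. So $u$ is a very weak solution. In case (i) it agrees with $\bar u$ at $t_0$ and $t_1$, so no jump is created there. Finally,
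$$
\Big|\int_{t_0}^t(u^m-\bar u^m)\,ds-W_0(t)\Big|\le\sum_{n\ge1}\eps_n\le\eps .
$$
As $W_0$ and $\eps$ are arbitrary, there are infinitely many such solutions.
\end{proof}

\section{Comments and extensions}

\noindent{\sc $\bullet$ The integrability threshold.} By Theorems~\ref{T3} and~\ref{T4}, uniqueness among sign-changing solutions in $L^q_\loc$ holds for $q\ge m+1$ and fails for $q<q_*$. We have not determined the threshold within $[q_*,m+1]$. For $m=2$ we have $q_*\approx2.09$.

\smallskip
\noindent{\sc $\bullet$ Admissible measures for $m<1$.} In this range our characterization is the solvability of \eqref{ell}, or equivalently the existence of one supersolution. We have not reduced it to an explicit condition like \eqref{growth}. The local case \cite{P2} suggests that for $m\le m_*$ such a condition must involve a capacity.

\smallskip
\noindent{\sc $\bullet$ Signed data.} Theorem~\ref{T3} assumes that the datum is a function and that its absolute value is admissible. Signed measures, and larger data with cancellations, are not covered.

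\smallskip
\noindent{\sc $\bullet$ The local equation.} Theorem~\ref{T4} includes $\sigma=2$. Thus the local H\"older continuity of nonnegative distributional solutions of the classical porous medium equation \cite{DK2} does not extend to solutions of changing sign. Indeed, if the solutions obtained from $\bar u=0$ in case (i) were locally bounded, Kato's inequality and $u,u^m\in C(I;L^1)$ would force them to vanish.

\end{document}
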